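\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{tikz}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}{Question}
\newtheorem*{thmmain}{Theorem \ref{thm:main}}
\newtheorem*{thmlink}{Theorem \ref{thm:link}}
\newtheorem*{thmtwist}{Theorem \ref{thm:twist}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\def\crn{\operatorname{\mathsf{cr}}}
\def\Crn{\operatorname{\mathsf{Cr}}}
\def\Ac{\operatorname{\mathsf{Ac}}}
\def\PC{\operatorname{\mathsf{PC}}}
\def\Ov{\operatorname{\mathsf{Ov}}}
\def\ex{\operatorname{\mathsf{ex}}}
\def\rop{\operatorname{\mathsf{rop}}}
\def\lk{\operatorname{\mathsf{Lk}}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\numberwithin{equation}{section}

\title[Asymptotic crossing number and satellites]{Asymptotic crossing number, crossing number\\ and satellites of knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

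\begin{document}

\begin{abstract}
The {\em asymptotic crossing number} of a knot gives lower bounds for the energy of knotted divergence free fields and for ropelength. Freedman and He, who introduced it in 1991, conjectured that it equals the crossing number. We disprove this conjecture, and also the weaker conjecture of Cantarella, Kusner and Sullivan about the {\em parallel overcrossing number}: among prime knots, both invariants fall below the crossing number by arbitrarily large amounts. The same knots $K$ have, for every $d\geq 2$, a $d$--strand cable with fewer than $d^2\Crn(K)$ crossings. The proof combines an explicit link with an exact computation of the crossing number for a class of highly twisted knots.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

For disjoint links $A$ and $B$ in $3$--space, the {\em overcrossing number} $\Ov(A,B)$ is the least number of times $A$ passes over $B$ in a diagram of $A\cup B$. The {\em asymptotic crossing number} of a knot $K$, defined by Freedman and He \cite{FH}, is
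\begin{equation}\label{eq:Ac}
\Ac(K)=\inf_{A,B}\frac{\Ov(A,B)}{|\deg A|\,|\deg B|},
\end{equation}
where $A$ and $B$ range over disjoint knots of nonzero homological degree in a tubular neighborhood of $K$. If we allow only pairs $A$, $B$ which bound an embedded annulus with core $K$, we obtain the {\em parallel overcrossing number} $\PC(K)$ of Cantarella, Kusner and Sullivan \cite{CKS}. These invariants are related to the genus $g(K)$ and the crossing number $\Crn(K)$ by
\begin{equation}\label{eq:chain}
2g(K)-1\leq \Ac(K)\leq \PC(K)\leq \Crn(K).
\end{equation}
The first inequality is a theorem of \cite{FH}, and the last comes from doubling a minimal diagram.

It is $\Ac(K)$ which appears in the lower bound of \cite{FH} for the energy of a divergence free field in a knotted tube, and in the ropelength estimate
\[
\rop(K)\geq 2\pi+2\pi\sqrt{\Ac(K)}
\]
of \cite{CKS}. In practice one has to replace $\Ac(K)$ by $2g(K)-1$. The resulting bound can be much weaker than those based on the crossing number, as the comparison made by Komendarczyk and Michaelides \cite{KM} shows. This leads to the basic question about $\Ac$.

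\begin{prob}\label{q:FH}
Is $\Ac(K)=\Crn(K)$ for every knot $K$? Is at least $\PC(K)=\Crn(K)$?
\end{prob}

The first equality was conjectured in \cite{FH} (see also \cite[Chapter III]{AK} and \cite{Lackenby}), and the second in \cite{CKS}. There is a companion question about a single satellite, in which all crossings are counted. The usual diagram of a $d$--strand satellite has $d^2$ crossings for each crossing of $K$, and it is natural to expect that none of them can be saved, cf.\ \cite{Ketchell}.

\begin{prob}\label{q:sat}
Does every satellite $K'$ of $K$ with winding number $d$ satisfy $\Crn(K')\geq d^2\Crn(K)$?
\end{prob}

Even the inequality $\Crn(K')\geq\Crn(K)$ is open \cite[Problem 1.67]{Kirby}. Lackenby \cite{Lackenby} proved $\Crn(K')\geq 10^{-13}\Crn(K)$, He \cite{He} gave a bound quadratic in $d$ for hyperbolic $K$, and Ketchell \cite{Ketchell} recently gave one involving the wrapping number. For cables of adequate knots, Kalfagianni and McConkey \cite{KMc} answered Question \ref{q:sat} affirmatively. Our main result answers both questions in the negative.

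\begin{thm}\label{thm:main}
For every $k\geq 1$ there are infinitely many prime knots $K$ such that
\begin{equation}\label{eq:main1}
\Ac(K)\leq\PC(K)\leq \Crn(K)-2k,
\end{equation}
and such that, for every $d\geq 2$, some $d$--strand cable knot $K'$ of $K$ satisfies
\begin{equation}\label{eq:main2}
\Crn(K')\leq d^2\Crn(K)-2k\Bigl\lfloor \frac{d^2}{4}\Bigr\rfloor+d-1<d^2\Crn(K).
\end{equation}
\end{thm}

The idea is the following. We make one arc of a diagram have two equally good routes, each of which forces a crossing further along the same strand. A single strand must pay for that crossing. Two parallel strands can take different routes, and then each pays for its own crossing while the two mutual crossings disappear. The difficulty lies in proving that the original diagram is minimal. We first do this for a link, where linking numbers account for almost all crossings.

\begin{thm}\label{thm:link}
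The link $L$ constructed in Section \ref{S:link} has $1164$ components, all unknotted, and $\Crn(L)=99995$. It has a parallel copy $L'$ with
\[
\Ov(L,L')\leq \Crn(L)-2,\qquad \Crn(L\cup L')\leq 4\Crn(L)-2.
\]
\end{thm}

To obtain knots, we fuse the components along long twist regions. Let $D$ be a diagram of an oriented link $L$, with $\crn(D)$ crossings. A {\em connecting arc} is an arc in a face of $D$ which joins two different components, at places where they run in opposite directions. Given disjoint connecting arcs, let $H$ be the graph whose vertices are the components of $L$ and whose edges are these arcs. Replace each arc by a thin oval. The oval comes close to $D$ at two places, called {\em sites}, and we orient it to run parallel to $D$ at both. If there are $r$ sites in all, let $D(n_1,\ldots,n_r)$ be the diagram obtained by inserting $n_i\geq 0$ positive half twists at the $i$th site, and let $L(n_1,\ldots,n_r)$ be its link.

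\begin{thm}\label{thm:twist}
Suppose that $\crn(D)=\Crn(L)$, all components of $L$ are unknotted, and $H$ is $2$--connected. Choose $\epsilon_i\in\{0,1\}$ so that $L(\epsilon_1,\ldots,\epsilon_r)$ is a knot. Then for all large $n$ the knot $K_n=L(2n+\epsilon_1,\ldots,2n+\epsilon_r)$ is prime, and
\begin{equation}\label{eq:twist}
\Crn(K_n)=\Crn(L)+\sum_{i=1}^r(2n+\epsilon_i).
\end{equation}
\end{thm}

Several ingredients have precedents. De Mesmay, Schaefer and Sedgwick \cite{dMSS} used linking numbers to encode graph drawing problems in link diagrams. Baker and Motegi \cite{BM} found the leading term of the crossing number in a coherent twist family, whereas we need the exact value. Bounding the signature by means of subsurfaces is a familiar method for positive knots, see \cite{BDL}. Futer, Kalfagianni and Purcell \cite{FKP} used geometric limits of diagrams with boundedly many twist regions to recognize short geodesics as crossing circles, and we use that idea as well.

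The link $L$ is constructed in Section \ref{S:link}, where Theorem \ref{thm:link} is proved by elementary means. Section \ref{S:twist}, which is independent of it, treats twist regions and proves Theorem \ref{thm:twist}. In Section \ref{S:proof} we combine the two and comment on what remains open.

\section{Linking numbers and minimal diagrams}\label{S:link}

Diagrams are drawn on $S^2=\R^2\cup\{\infty\}$. Links lie in $S^2\times\R\subset S^3$, and the last coordinate is called {\em height}.

We begin with a plane graph, shown in Figure \ref{fig:link}. Let $\Omega=[-7,7]\times[-5,5]$ and
\[
\begin{gathered}
c_0=(-7,0),\quad c_1=(-1,-5),\quad c_2=(1,-5),\quad c_3=(2,-5),\quad c_4=(3,-5),\\
c_{i+5}=-c_i\quad (0\leq i\leq 4),\qquad p=(-1,2),\qquad q=(1,-2),\qquad z=\infty.
\end{gathered}
\]
The {\em wheel} consists of the ten arcs into which the $c_i$ divide $\partial\Omega$, and ten spokes from the $c_i$ to $z$, drawn outside $\Omega$ with interiors missing the horizontal axis. The graph $G$ is the wheel together with the vertical edges $c_1p$, $pc_7$, $c_2q$, $qc_6$. It is $2$--connected.

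\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=.45,font=\small]
\draw[gray,line width=1.6pt] (-7,-5) rectangle (7,5);
\draw[gray,line width=1.6pt] (-1,-5)--(-1,5) (1,-5)--(1,5);
\draw[thick] (-6,0)--(-4,-2)--(1,-2)--(-3,-1)--(-3,5) to[bend left=70] (-2,5)--(-2,0)--(2,0)--(2,-5) to[bend right=70] (3,-5)--(3,1)--(-1,2)--(4,2)--(6,0);
\draw[thick,blue] (-6,0)--(-5,-4)--(5,-4)--(6,0);
\draw[thick,blue,dashed] (-6,0)--(-5,4)--(5,4)--(6,0);
\draw[double] (6,0)--(8.6,0) (-8.6,0)--(-6,0);
\foreach \x/\y in {-7/0,-1/-5,1/-5,2/-5,3/-5,7/0,1/5,-1/5,-2/5,-3/5,-1/2,1/-2} \fill (\x,\y) circle (.16);
\foreach \x/\i in {-1/1,.9/2,2/3,3.2/4} \node at (\x,-5.9) {$c_{\i}$};
\foreach \x/\i in {1/6,-.9/7,-2/8,-3.2/9} \node at (\x,5.9) {$c_{\i}$};
\node at (-7.7,.6) {$c_0$}; \node at (7.7,.6) {$c_5$};
\node at (-.5,2.6) {$p$}; \node at (.5,-2.6) {$q$};
\node at (-3.6,1.5) {$\gamma$};
\node[blue] at (-3.2,-3.4) {$m_{-1}$}; \node[blue] at (3.2,3.4) {$m_{1}$};
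\begin{scope}[xshift=11cm]
\draw[thick] (0,-2)--(2.2,-1.63) (3.8,-1.37)--(6,-1) (0,-1)--(6,-2);
\draw[thick,dashed] (0,2)--(2.2,1.63) (3.8,1.37)--(6,1) (0,1)--(6,2);
\node at (3,2.7) {$V_1$}; \node at (3,-2.7) {$V_{-1}$};
\node at (0,0) {$t=0$}; \node at (6,0) {$t=1$};
\end{scope}
\end{tikzpicture}
\caption{Left: the graph $G$ in gray, without its spokes, and the paths $\gamma$, $m_{\pm1}$. The corridor is the double line through $\infty$. Right: the curves $V_{\pm1}$ inside the corridor.}\label{fig:link}
\end{figure}

Next we build an annulus. Let $\gamma$ be the embedded polygonal path through
\[
\begin{gathered}
(-6,0),\ (-4,-2),\ q,\ (-3,-1),\ c_9,\ c_8,\ (-2,0),\\
(2,0),\ c_3,\ c_4,\ (3,1),\ p,\ (4,2),\ (6,0),
\end{gathered}
\]
with the steps $c_9c_8$ and $c_3c_4$ bent slightly out of $\Omega$. Fix a very small $\rho>0$. The {\em corridor} is a thin strip which follows the horizontal axis from $(6,0)$ through $c_5$, $z$, $c_0$ to $(-6,0)$. Give it coordinates $(t,u)\in[0,1]\times[-2,2]$, in which $(0,u)$ and $(1,u)$ are the points $(6,\rho u)$ and $(-6,\rho u)$ of the plane. For $s\in[-1,1]$, let $V_s$ be the closed curve made of four pieces:
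\begin{itemize}
\item[$(i)$] a close parallel copy $\gamma_s$ of $\gamma$ from $(-6,\rho s)$ to $(6,\rho s)$, which has height $-1$ until it has passed $c_3$, rises between $c_3$ and $c_4$, and then has height $1$;
\item[$(ii)$] the {\em first passage} through the corridor, $u=(1+t)s$, at height $1-t$;
\item[$(iii)$] the polygonal path $m_s$ through $(-6,2\rho s)$, $(-5,4s)$, $(5,4s)$, $(6,2\rho s)$, at height $0$;
\item[$(iv)$] the {\em second passage} through the corridor, $u=(2-t)s$, at height $-t$.
\end{itemize}
As $s$ varies, each piece sweeps out a band which projects injectively to $S^2$. The bands $(i)$ and $(iii)$ have different heights where they overlap, and so do $(ii)$ and $(iv)$. Hence the curves $V_s$ foliate an embedded annulus $\mathcal A$. They are unknotted, since the height rises only once and falls only once along them. Put $V=V_{-1}$.

Around each of the $13$ vertices of $G$ draw $35$ concentric circles, called {\em rings}, which are small but much larger than $\rho$. Along each edge draw thin nested ovals, called {\em loops}, whose tips lie just inside the innermost rings at the ends of the edge. We use $35$ loops for each of the $20$ edges of the wheel, and $2$ loops for each of the other four edges. The loops are pairwise disjoint, and near the vertices they miss the corridor and the paths $\gamma_s$. Crossings are chosen by two rules:
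\begin{itemize}
\item[$(a)$] a loop, or a piece $(i)$, $(ii)$, $(iv)$ of $V_s$, passes over a ring when entering it and under the ring when leaving it;
\item[$(b)$] the loops of the edges at $p$ pass over $\mathcal A$, and those of the edges at $q$ pass under $\mathcal A$.
\end{itemize}
We keep the rings and loops at $p$ at positive heights, and those at $q$ at negative heights. No other ring or loop meets the projection of the band $(iii)$, so all rings and loops can be taken disjoint from $\mathcal A$. Orient them clockwise around the small discs they bound, which makes all crossings in $(a)$ positive.

Let $L$ be the union of the rings, the loops and $V$, and let $D$ be the diagram just described. It has $33\cdot35+8+1=1164$ unknotted components.

\begin{lem}\label{lem:annulus}
Let $\frac34\leq |s|,|s'|\leq 1$, where $s=s'$ is allowed.
\begin{enumerate}
\item $V_s$ passes over, and under, each ring and each loop as many times as $V$ does.
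\item $m_s$ crosses $\gamma_{s'}$ twice. It passes over both times if $s>0$, and exactly once if $s<0$.
\item The first passage of $V_s$ crosses the second passage of $V_{s'}$ once if $ss'>0$, and not at all if $ss'<0$.
\end{enumerate}
There are no other crossings among these curves $V_s$.
\end{lem}
\begin{proof}
The path $m_s$ misses all rings and crosses each of the lines $c_1c_7$ and $c_2c_6$ once, which gives (1). It meets $\gamma$ at $(-3,4s)$ and $(-2,4s)$ if $s>0$, and $\gamma_{s'}$ has height $-1$ at both places. It meets $\gamma$ at $(2,4s)$ and $(3,4s)$ if $s<0$, and there the heights are $-1$ and $1$. Finally, $(1+t)s=(2-t)s'$ has a solution $t\in[0,1]$ precisely when $\frac12\leq s/s'\leq 2$.
\end{proof}

For any diagram $D'$ of $L$, let $\crn_{i,j}(D')$ be the number of crossings between the components $L_i$ and $L_j$. Define the {\em excess} of $D'$ by
\begin{equation}\label{eq:excess}
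\begin{split}
\ex(D')&=\crn(D')-2\sum_{i<j}|\lk(L_i,L_j)|\\
&=\#\{\text{self-crossings}\}+\sum_{i<j}\bigl(\crn_{i,j}(D')-2|\lk(L_i,L_j)|\bigr).
\end{split}
\end{equation}
Every term of the last sum is nonnegative and even. In $D$, the linking numbers account exactly for the crossings in rule $(a)$. Each of the $708$ loops visits two vertices and $V$ makes twelve visits, so there are $70(2\cdot708+12)=99960$ such crossings. The curve $V$ also crosses the vertical edges eight times, meeting four strands each time, and crosses itself three times. Thus
\begin{equation}\label{eq:D}
\ex(D)=32+3=35,\qquad \crn(D)=99995.
\end{equation}

Call $V$ and the eight loops at $p$ and $q$ the {\em light} components. Their pairwise linking numbers vanish. Number the rings at each vertex, and the loops along each edge of the wheel, from $1$ to $35$. The components with a given number form a {\em frame}. A frame is {\em clean} in $D'$ if each of its components $L_i$ has no self-crossings and satisfies $\crn_{i,j}(D')=2|\lk(L_i,L_j)|$ for every other component $L_j$ of $L$.

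\begin{lem}\label{lem:visits}
Suppose that $D'$ has a clean frame, and erase the other frames. Then the remaining rings bound pairwise disjoint discs $O_v\subset S^2$, indexed by the vertices of $G$. A loop of an edge $vw$ visits $O_v$ and $O_w$ once each, and no other disc. The curve $V$ visits the discs in the cyclic order
\begin{equation}\label{eq:word}
c_4,\ p,\ c_5,\ z,\ c_0,\ c_5,\ z,\ c_0,\ q,\ c_9,\ c_8,\ c_3.
\end{equation}
\end{lem}
\begin{proof}
The rings are disjoint simple closed curves in $D'$. Fix a vertex $v$. Since $G-v$ is connected and linked components must cross, the other rings and the loops of the edges of $G-v$ form a connected set. It misses the ring at $v$. Let $O_v$ be the disc bounded by this ring which does not contain that set. None of these discs contains the boundary of another, so they are disjoint.

All crossings involving a ring are positive, because the frame is clean. Consequently each visit of a curve to $O_v$ consists of one overcrossing and one undercrossing with $\partial O_v$, and contributes $1$ to the linking number. This proves the claim about loops.

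The rings form an unlink, whose group $F$ is free. Both $D'$ and $D$ restrict to crossingless diagrams of this unlink, and so provide Wirtinger bases $\{x_v\}$ and $\{y_v\}$ of $F$, respectively. Here $y_v$ is conjugate to $x_v$, as both are positive meridians. In either basis, the conjugacy class of a loop or of $V$ is the positive cyclic word which lists its visits. It remains to show that the two bases differ by an inner automorphism.

In the Cayley tree of $\{x_v\}$, the element $y_v$ translates by $1$ along a line $\ell_v$ all of whose edges are labelled $x_v$. If $vw$ is an edge of $G$, its loop shows that $y_vy_w$ is conjugate to $x_vx_w$, and so has translation length $2$. If $\ell_v$ and $\ell_w$ were at distance $h>0$, this length would be $2+2h$. Hence they meet, in a single vertex $o_{vw}$. A simple cycle in $G$ now gives a closed path in the tree, which joins consecutive points $o_{vw}$ along the lines $\ell_v$. Its segments carry pairwise different labels, so it does not backtrack and must be constant. Any two edges of $G$ lie on a common simple cycle, so all the $o_{vw}$ equal one vertex $g\in F$. Then $y_v=gx_vg^{-1}$ for all $v$.
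\end{proof}

\begin{thmlink}
The link $L$ has $1164$ components, all unknotted, and $\Crn(L)=99995$. It has a parallel copy $L'$ with $\Ov(L,L')\leq \Crn(L)-2$ and $\Crn(L\cup L')\leq 4\Crn(L)-2$.
\end{thmlink}
\begin{proof}
Let $L'$ consist of $V_1$ and the blackboard parallels of the rings and loops. By Lemma \ref{lem:annulus}, $V$ passes over $V_1$ once and $V_1$ passes over $V$ three times, whereas a blackboard parallel would give three and three. All other counts agree with those for the blackboard double of $D$. So it suffices to prove that $D$ is minimal.

By \eqref{eq:D} we must exclude a diagram $D'$ with $\ex(D')\leq34$. A self-crossing spoils at most one frame, and a nonzero term of the last sum in \eqref{eq:excess} is at least $2$ and spoils at most two frames. Thus $D'$ has a clean frame. Moreover,
\begin{equation}\label{eq:34}
\text{there are at most $34$ crossings among the light components,}
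\end{equation}
self-crossings included. We will find $35$.

Erase the other frames, and collapse each disc $O_v$ of Lemma \ref{lem:visits} to a point $v$. Each loop becomes two paths between the ends of its edge. One path from each loop of the wheel gives an embedded wheel, crossed by no light component. The wheel is $3$--connected, so its faces are ten triangles and a disc bounded by the rim, which we again call $\Omega$. The light loops provide four paths $A_1,\ldots,A_4$ of the form $c_1pc_7$ and four paths $B_1,\ldots,B_4$ of the form $c_2qc_6$, no two sharing an arc. By \eqref{eq:word}, $V$ contains paths
\[
m=c_0c_5,\qquad \eta=c_8c_3,\qquad \alpha=c_4\,p\,c_5,\qquad \beta=c_0\,q\,c_9.
\]
The paths $A_i$, $B_j$, $m$, $\eta$ lie in $\Omega$ because their ends are not adjacent on the rim. Hence so do $p$, $q$, $\alpha$, $\beta$.

A generic path in $\Omega$ between two boundary points, simple or not, has two {\em sides}, namely the colors in the checkerboard coloring of its complement. The two boundary arcs lie on opposite sides, and another path crosses it an odd number of times exactly when its ends lie on opposite sides. It follows that each of the $17$ pairs
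\begin{equation}\label{eq:17}
(m,A_i),\quad (m,B_j),\quad (\eta,A_i),\quad (\eta,B_j),\quad (m,\eta)
\end{equation}
crosses an odd number of times, while each of the pairs
\begin{equation}\label{eq:even}
(\alpha,\eta),\quad (\beta,\eta),\quad (A_i,B_j)
\end{equation}
crosses an even number of times. Next, count crossings by setting
\[
a_i=|\beta\cap A_i|+\tfrac12\sum_j|A_i\cap B_j|,\qquad b_j=|\alpha\cap B_j|+\tfrac12\sum_i|A_i\cap B_j|.
\]
The path $B_j$ has $c_1,c_7$ on one side and $c_4,c_5$ on the other. If $p$ is on the first side, both halves of $\alpha$ cross $B_j$, and $b_j\geq2$. Otherwise both halves of every $A_i$ cross $B_j$, and $b_j\geq4$. The same dichotomy holds for $a_i$. Since $17+\sum a_i+\sum b_j\leq34$, the first case always occurs.

We have located $33$ crossings: one for each pair in \eqref{eq:17}, and two for each pair $(\alpha,B_j)$ and $(\beta,A_i)$. By \eqref{eq:34} there is at most one further crossing among the light components. By parity, each pair in \eqref{eq:17} crosses exactly once, and the pairs in \eqref{eq:even} do not cross. Choose $A=A_i$ and $B=B_j$ which are not involved in the further crossing. They are disjoint simple arcs. Let $x$ be the crossing of $m$ with $\eta$. It is the only self-crossing of $V$ among the $33$.

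Let $\Omega_A\subset\Omega$ be the disc cut off by $A$ which contains $B$, and let $\Omega_B$ be the disc cut off by $B$ which contains $A$. They cover $\Omega$. The substitution $c_i\leftrightarrow c_{i+5}$, $p\leftrightarrow q$, combined with the reversal of $V$, preserves \eqref{eq:word} and exchanges the roles of $A$ and $B$. So we may assume $x\in\Omega_A$.

Since $\alpha$ misses $\eta$, the point $p$ is on the same side of $\eta$ as $c_4$, opposite to $c_1$. Hence $\eta$ crosses $A$ at a point $y$ between $c_1$ and $p$, and the points $c_4,c_5,p,y$ occur in this cyclic order on $\partial\Omega_A$. Follow $\eta$ from $y$ to $x$, and then $m$ from $x$ to $c_5$. This path stays in $\Omega_A$, because $\eta$ and $m$ cross $A$ only once. The half $c_4p$ of $\alpha$ also lies in $\Omega_A$, so the two must cross. As $\alpha$ misses $\eta$, we obtain a crossing $x'$ of $\alpha$ with the part of $m$ between $x$ and $c_5$.

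Now return to $D'$ and smooth $V$ at $x$ according to its orientation. By \eqref{eq:word} this produces two closed curves, with itineraries
\[
x,\,c_3,\,c_4,\,p,\,c_5,\,z,\,c_0,\,x\qquad\text{and}\qquad x,\,c_5,\,z,\,c_0,\,q,\,c_9,\,c_8,\,x.
\]
They cross at $x'$. Two closed curves in $S^2$ cross an even number of times, so they have another crossing $x''$. Both $x'$ and $x''$ are self-crossings of $V$ different from $x$. This makes $35$ crossings and contradicts \eqref{eq:34}.
\end{proof}

\section{Twist regions and crossing number of knots}\label{S:twist}

In this section $L$, $D$, $H$ and $K_n$ are as in Theorem \ref{thm:twist}. If all the twist numbers are even, the crossing number is easy to find. Indeed, $L(2n,\ldots,2n)$ contains $L$ as a sublink, and each oval has linking number $n$ with two different components of $L$. Therefore
\begin{equation}\label{eq:evenlink}
\Crn\bigl(L(2n,\ldots,2n)\bigr)\geq\Crn(L)+2nr.
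\end{equation}
We reduce \eqref{eq:twist} to this estimate, by showing that an efficient diagram of $K_n$ must display all $r$ twist regions.

A {\em crossing disc} in an oriented diagram is a small vertical disc met by two adjacent strands, in the same direction. Its boundary is a {\em crossing circle}. We normalize the signature $\sigma$ to be positive on positive torus links, so that \cite{GLM}
\begin{equation}\label{eq:torus}
\sigma(T(2,h))=h-1,\qquad \sigma(T(3,h))=\tfrac43h+O(1).
\end{equation}

\begin{lem}\label{lem:template}
For every $b$ there is a finite list of knot diagrams, each equipped with disjoint crossing discs, with the following property. Any diagram $D'$ of a knot $K$ with $\crn(D')\leq\sigma(K)+b$ is obtained from a member of the list by inserting positive full twists at its discs.
\end{lem}
\begin{proof}
For a Seifert surface $F$, let $\nu(F)$ be the codimension in $H_1(F;\R)$ of a maximal positive definite subspace for the symmetrized Seifert form. Let $F$ be given by Seifert's algorithm on $D'$, with $s$ circles. Then $b_1(F)=\crn(D')-s+1$, and hence $\nu(F)+s-1\leq b$. In particular $s$ is bounded. If $F'$ is a connected surface made of some of the discs and bands of $F$, then $H_1(F')$ injects into $H_1(F)$, so
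\begin{equation}\label{eq:nu}
\tfrac12\bigl(b_1(F')-\sigma(\partial F')\bigr)\leq\nu(F')\leq\nu(F)\leq b.
\end{equation}
Apply this to two discs and the negative bands between them. By \eqref{eq:torus}, there are at most $b+1$ such bands. So $D'$ has boundedly many negative crossings.

Now fix distinct Seifert circles $S,S',S''$. Suppose that $h\geq2$ edges of $D'$ on $S$ lead from a positive crossing joining $S$ to $S'$, to a positive crossing joining $S$ to $S''$. The $2h$ ends of these edges alternate between the two types along $S$. By planarity $S'$ and $S''$ lie on opposite sides of $S$, so the three discs and these $2h$ bands form a surface with boundary $T(3,h)$ and first Betti number $2h-2$. By \eqref{eq:torus} and \eqref{eq:nu}, $h$ is bounded.

Thus all but boundedly many edges of $D'$ connect two positive crossings which join the same pair of Seifert circles. If both edges leaving a crossing are of this kind, they end at the same crossing, namely the next one in the annulus between the two circles. Since $D'$ is connected, they bound a bigon face. So $D'$ consists of boundedly many single crossings and chains of positive crossings on two parallel strands. Removing full twists from these chains leaves a knot diagram with boundedly many crossings.
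\end{proof}

We will use the following facts about compact orientable $3$--manifolds.
\begin{itemize}
\item[(F1)] An irreducible manifold with nonempty incompressible toral boundary splits along incompressible tori into hyperbolic and Seifert fibered pieces. The hyperbolic pieces of any such splitting, with their complete metrics, are unique up to isotopy. This combines the JSJ decomposition, hyperbolization and Mostow--Prasad rigidity, see \cite{Hatcher,Thurston82,Waldhausen}.
\item[(F2)] Fill some cusps of a finite volume hyperbolic manifold along slopes which all tend to infinity. The results are eventually hyperbolic. The cores of the fillings are geodesics with lengths tending to $0$, and the lengths of all other primitive closed geodesics stay bounded away from $0$ \cite{Thurston}, \cite[Chapter E]{BP}.
\item[(F3)] An essential surface in an irreducible Seifert fibered manifold is isotopic to a vertical or a horizontal one \cite{Hatcher}. In a manifold as in (F1), an incompressible torus which is homotopic into the boundary is boundary parallel. If $P$ is a pair of pants, an incompressible pair of pants in $P\times I$ with boundary $\partial P\times\{\frac12\}$ is isotopic to $P\times\{\frac12\}$ \cite[\S\S3, 5]{Waldhausen}.
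\end{itemize}
For a nontrivial knot $K$ and small $\delta>0$, let $\mathcal S_\delta(K)$ be the union of the closed geodesics shorter than $\delta$ in the hyperbolic pieces of its exterior. By (F1), this link is well defined up to isotopy in $S^3\setminus K$. We write $\mu$ and $\lambda$ for the meridian and the preferred longitude of a crossing circle.

\begin{lem}\label{lem:short}
Fix a diagram of a knot $J$ with disjoint crossing discs, bounded by $C'_1,\ldots,C'_l$, $l\geq1$. Let $J'$ be obtained by inserting $n_j$ positive full twists at the $j$th disc. If $\delta$ is small enough, then for all sufficiently large $n_1,\ldots,n_l$ the link $\mathcal S_\delta(J')$ is isotopic in $S^3\setminus J'$ to a sublink of $C'_1\cup\dots\cup C'_l$, provided $J'$ is nontrivial.
\end{lem}
\begin{proof}
The exterior of $J'$ is obtained from the exterior $X'$ of $J\cup C'_1\cup\dots\cup C'_l$ by filling along the slopes $\mu_j-n_j\lambda_j$, and the cores are the crossing circles. Suppose that $\lambda_i$ and $\lambda_j$, $i\neq j$, bound an annulus in $X'$. Twisting along it replaces $(n_i,n_j)$ by $(n_i+n_j,0)$ and preserves the cores, so we may discard $C'_j$. Repeating this, we may assume that there is no such annulus.

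Since $|\lk(J,C'_j)|=2$, the manifold $X'$ is irreducible and is neither a solid torus nor $T^2\times I$. Consider its JSJ pieces, each of which has at least one unfilled boundary torus. The hyperbolic ones remain hyperbolic by (F2). In a Seifert piece $Q$ the fibration extends over the fillings. The $j$th core becomes a regular fiber if the fiber slope is $\lambda_j$, and a singular fiber of large order otherwise. The filled piece is irreducible, and has incompressible boundary unless it is a solid torus.

Suppose that it is a solid torus, so that its base is a disc with at most one cone point. As $Q$ is neither a solid torus nor $T^2\times I$, its filled tori and singular fibers number at least two in total. So the fiber slope on some filled torus is $\lambda_j$. Then the fibers have linking number zero with every $C'_i$, and the fiber slope on every filled torus of $Q$ is the longitude. By our assumption on annuli, $Q$ has just one filled torus, and hence one singular fiber, of order $a\geq2$. Thus $Q\cup N(C'_j)\subset S^3$ is a fibered solid torus in which $C'_j$ and $\lambda_j$ are regular fibers. They are parallel $(a,a')$--cables of its core, with $\gcd(a,a')=1$, and so have linking number $aa'\neq0$. This is a contradiction.

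Therefore the filled pieces give a splitting of the exterior of $J'$ as in (F1), and the lemma follows from (F2).
\end{proof}

We turn to the crossing discs $\Delta_1,\ldots,\Delta_r$ at the sites of $K_n$. Put $C_i=\partial\Delta_i$ and $C=\bigcup C_i$. Let $X$ be the exterior of $K_n\cup C$, and let $P_i=\Delta_i\cap X$, a pair of pants. Up to homeomorphism, $X$ and the $P_i$ do not depend on $n$. The manifold $X$ is irreducible, by linking numbers. The $P_i$ are incompressible, since their boundary curves are nonzero in $H_1(X)$.

Let $E$ be $X$ cut along all the $P_i$. The half twists can be confined to neighborhoods of the discs, so $E$ is also the exterior of the connected complex
\[
\Gamma=L_0\cup\Delta_1\cup\dots\cup\Delta_r,\qquad L_0=L(0,\ldots,0).
\]
The surface $\partial E$ consists of two copies of each $P_i$ and of annuli from $\partial X$. We call the cores of these annuli {\em cuffs}. They are the longitudes $\lambda_i$ and the meridians of the arcs into which the discs divide $L_0$. Let $H_0$ be the graph whose vertices are the components of $L_0$ and whose edges are the sites. It is obtained by subdividing each edge of $H$, so it is $2$--connected and has no multiple edges.

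\begin{lem}\label{lem:cuffs}
Let $R\subset E$ be a properly embedded annulus whose boundary curves are parallel in $\partial E$ to cuffs. Then both are parallel to the same cuff and to no other, and $R$ is parallel to the annulus between them in $\partial E$.
\end{lem}
\begin{proof}
We first check that the cuffs represent distinct nonzero classes in $H_1(E;\Z/2)$, by linking them with cycles in $\Gamma$. The cuff $\lambda_i$ links exactly two components of $L_0$, and this pair determines $i$. The meridian of an arc $e$ links exactly one component, say $J$. Since $H_0-J$ is connected, $e$ lies on a cycle in $\Gamma$ which uses no other arc of $J$. This cycle distinguishes the meridian of $e$ from those of the other arcs of $J$.

So the two curves of $\partial R$ are parallel to the same cuff and bound an annulus $R'\subset\partial E$. The torus $R\cup R'$ bounds a region $T\subset E$. The core of $R'$ bounds a disc $\Delta$ in $N(\Gamma)$ which meets some component $J$ of $L_0$ in exactly one point. Attaching the $2$--handle $\Delta\times I$ to $T$ along $R'$ gives a region in $S^3$ bounded by a sphere, that is, a ball. It meets $J$ in one arc, whose exterior is $T$ with meridional annulus $R'$. As $J$ is unknotted, the arc is trivial. Hence $T$ is a product between $R$ and $R'$.
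\end{proof}

\begin{lem}\label{lem:rigid}
\begin{enumerate}
\item All of $\partial X$ lies in a single JSJ piece of $X$, which is hyperbolic.
\item Let $\Delta'_1,\ldots,\Delta'_r$ be disjoint discs with $\partial\Delta'_i=C_i$, each meeting $K_n$ transversely in two points. Then an isotopy of the pair $(S^3,K_n)$ carries each $\Delta'_i$ to $\Delta_i$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $P=\bigcup P_i$. Recall that an essential simple closed curve in a pair of pants is parallel to exactly one boundary curve.

(1) Isotope the JSJ tori to meet $P$ in as few curves as possible. By irreducibility and incompressibility, the curves are essential in both surfaces. A torus which meets $P$ is therefore cut into annuli to which Lemma \ref{lem:cuffs} applies. By minimality none of them is parallel into a copy of some $P_i$. So each is parallel to an annulus consisting of one annulus of $\partial X$ and two collars in $P$. These parallelisms fit together along the collars to give a homotopy of the torus into $\partial X$, which is impossible by (F3).

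Thus the tori miss $P$, and the connected set $P\cup\partial X$ lies in one piece. This piece is not Seifert fibered. Indeed, the essential surface $P_1$ is not vertical, being a pair of pants, and it is not horizontal, since it misses $\partial N(C_2)$.

(2) The pairs of pants $P'_i=\Delta'_i\cap X$ have the same boundary slopes as the $P_i$, and are likewise incompressible. Isotope $P'=\bigcup P'_i$ so that $\partial P'$ misses $\partial P$ and, subject to this, $P'\cap P$ has as few curves as possible. If any remain, an outermost one cuts off a collar $R$ of a boundary curve of $P'$, with $R$ properly embedded in $E$. By Lemma \ref{lem:cuffs}, $R$ is parallel to the union of an annulus in $\partial X$ and a collar in $P$. Pushing the product region across $P$ reduces the intersection. Hence $P'\cap P=\varnothing$.

Now regard $P'_i\subset E$ as a surface in the exterior of $L_0\cup C$. Let $J$ be the component of $L$, and $Y$ the oval, at the $i$th site. Capping off $P'_i$ gives a disc bounded by $C_i$ which meets $L_0$ twice. By linking numbers, it meets each of $J$ and $Y$ once. Together with $\Delta_i$ it forms a sphere. The remaining components of $L_0$ and the remaining discs $\Delta_j$ miss this sphere. Their union is connected, because $H_0-J$ is connected and has $Y$ as a leaf. So one ball $Z$ bounded by the sphere contains none of them.

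Since $J$ is unknotted, $J\cup Y$ is the closure of the trivial $2$--braid with axis $C_i$ and fiber disc $\Delta_i$. The exterior of $J\cup Y\cup C_i$, cut along $P_i$, is therefore $P_i\times I$. By (F3), $P'_i$ divides it into two products. The one lying in $Z$ is contained in $E$, so $P'_i$ is parallel to $P_i$ in $X$. This product region misses $\partial N(C_j)$ for $j\neq i$, and hence contains neither $P_j$ nor $P'_j$. The $r$ product regions are thus disjoint, and they give the required isotopy.
\end{proof}

\begin{thmtwist}
Under the stated hypotheses on $L$, $D$, $H$ and the $\epsilon_i$, for all large $n$ the knot $K_n$ is prime and $\Crn(K_n)=\Crn(L)+\sum_i(2n+\epsilon_i)$.
\end{thmtwist}
\begin{proof}
The exterior of $K_n$ is obtained from that of $K_0\cup C$ by filling along the slopes $\mu_i-n\lambda_i$. By Lemma \ref{lem:rigid}(1) and (F2), for large $n$ the JSJ piece containing $\partial N(K_n)$ is hyperbolic, so $K_n$ is prime. Moreover, for each small $\delta$ and all large $n$,
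\begin{equation}\label{eq:short}
\mathcal S_\delta(K_n)=C.
\end{equation}

Seifert's algorithm, applied to the given diagram of $K_n$, produces a surface with first Betti number $2nr+O(1)$. It contains $r$ copies of the standard surface of $T(2,2n)$ in disjoint balls, and these span a positive definite subspace of dimension $r(2n-1)$. Therefore
\begin{equation}\label{eq:sig}
\sigma(K_n)\geq2nr-O(1).
\end{equation}

The given diagram shows that $\Crn(K_n)$ is at most the claimed value. Suppose that for infinitely many $n$ there is a diagram $D_n$ of $K_n$ with
\begin{equation}\label{eq:less}
\crn(D_n)<\Crn(L)+2nr+\sum_i\epsilon_i.
\end{equation}
By \eqref{eq:sig}, Lemma \ref{lem:template} applies to all the $D_n$ with the same $b$. Pass to a subsequence along which they come from a single member of the list, and each twist number is constant or tends to infinity. Absorbing the constant ones into the diagram puts us in the situation of Lemma \ref{lem:short}.

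Fix a large $n$ in the subsequence. By Lemma \ref{lem:short} and \eqref{eq:short}, $D_n$ has $r$ long positive twist regions whose crossing circles form a link isotopic to $C$ in $S^3\setminus K_n$. Number their crossing discs $\Delta'_1,\ldots,\Delta'_r$ accordingly. By Lemma \ref{lem:rigid}(2), an isotopy of $(S^3,K_n)$ carries each $\Delta'_i$ to $\Delta_i$.

Inserting a negative half twist at a twice punctured disc is an operation which depends only on the disc and on the orientation of $S^3$. Perform it at every disc with $\epsilon_i=1$. Done at the $\Delta_i$, it produces $L(2n,\ldots,2n)$. Done at the $\Delta'_i$, it removes $\sum_i\epsilon_i$ crossings from $D_n$. By \eqref{eq:less}, we obtain a diagram of $L(2n,\ldots,2n)$ with fewer than $\Crn(L)+2nr$ crossings, contradicting \eqref{eq:evenlink}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{S:proof}

Let $L$, $D$ and $\mathcal A$ again be the link, diagram and annulus of Section \ref{S:link}. We need connecting arcs which do not disturb $\mathcal A$.

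\begin{lem}\label{lem:arcs}
The split union of $k$ copies of $L$ has a minimal diagram, made of $k$ disjoint copies of $D$, with a system of connecting arcs whose graph $H$ is $2$--connected. The ovals and twist regions can be placed away from the bands $(ii)$, $(iii)$, $(iv)$ in every copy of $\mathcal A$, and, in projection, away from the corridors and from the paths $m_s$ with $|s|\geq\frac34$.
\end{lem}
\begin{proof}
At a crossing of two different components, a short arc across a corner formed by an incoming and an outgoing strand is a connecting arc. Choose one such arc for each ring and each loop which crosses it. Choose two more which join $V$ to two different rings at $c_3$. The resulting graph is obtained from the subdivision of $G$ by replicating vertices and then adding one vertex with two distinct neighbors, so it is $2$--connected.

These arcs miss the corridor and the paths $m_s$ with $|s|\geq\frac34$. The only ones which meet the projection of the band $(iii)$ lie near $p$ or $q$. The strands they join are both above that band near $p$, and both below it near $q$. We put the ovals and twists on the same side as the strands.

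Let $\Phi$ be the face of $D$ in the middle of the triangle $zc_1c_2$. It misses the projection of $\mathcal A$. It is bounded by arcs of three rings and three loops, which orient $\partial\Phi$ coherently. Draw $k$ copies of $D$ side by side, each with $\Phi$ as its outer face. Any arc in the common outer face which joins two different copies is then a connecting arc. Join each copy to the next by two such arcs, ending on four different components. The graph remains $2$--connected. The diagram is minimal by Theorem \ref{thm:link}, since any diagram of the split union contains a diagram of each copy.
\end{proof}

\begin{thmmain}
For every $k\geq 1$ there are infinitely many prime knots $K$ with $\Ac(K)\leq\PC(K)\leq \Crn(K)-2k$, and such that, for every $d\geq 2$, some $d$--strand cable knot $K'$ of $K$ satisfies
\[
\Crn(K')\leq d^2\Crn(K)-2k\Bigl\lfloor \frac{d^2}{4}\Bigr\rfloor+d-1<d^2\Crn(K).
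\]
\end{thmmain}
\begin{proof}
Take the diagram and arcs of Lemma \ref{lem:arcs}. Set $\epsilon_i=1$ on the edges of a spanning tree of $H_0$, and $\epsilon_i=0$ on the other edges. A half twist between two different components merges them, so this choice gives a knot. Let $K=K_n$ with $n$ large. By Theorem \ref{thm:twist}, $K$ is prime and its given diagram $D_K$ is minimal. Different values of $n$ give different crossing numbers, and hence different knots.

In each of the $k$ copies, $K$ contains the pieces $(ii)$, $(iii)$, $(iv)$ of $V$ unchanged. Use the corresponding bands of $\mathcal A$ along these pieces, and a narrow blackboard band along the rest of $D_K$. By Lemma \ref{lem:arcs} this is an embedded annulus. It is foliated by parallel copies $K^s$, $s\in[-1,1]$, of $K=K^{-1}$, where $K^s$ follows $V_s$ along those pieces.

Choose $d$ distinct generic values of $s$, of which $a=\lfloor d/2\rfloor$ lie in $[\frac34,1]$ and $b=\lceil d/2\rceil$ lie in $[-1,-\frac34]$, and consider the union of the corresponding curves $K^s$. By Lemma \ref{lem:annulus}(3), each of the $k$ crossings between a first and a second passage in $D_K$ gives rise to $a^2+b^2=d^2-2ab$ crossings. By Lemma \ref{lem:annulus}(1) and (2), the number of remaining crossings is $d^2(\Crn(K)-k)$. The total is
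\begin{equation}\label{eq:parallel}
d^2\Crn(K)-2kab=d^2\Crn(K)-2k\Bigl\lfloor \frac{d^2}{4}\Bigr\rfloor.
\end{equation}
Inserting the braid $\sigma_1\cdots\sigma_{d-1}$ in a narrow part of the annulus turns this link into a $d$--strand cable knot of $K$, at the cost of $d-1$ crossings. Since $2\lfloor d^2/4\rfloor\geq d$ for $d\geq2$, this proves \eqref{eq:main2}.

Finally, count the crossings of $K^{-1}$ over $K^{1}$. In each copy $V$ has three self-crossings, whereas by Lemma \ref{lem:annulus} the curve $V_{-1}$ passes over $V_1$ only once. The other crossings of $D_K$ contribute one each. Hence $\Ov(K^{-1},K^1)\leq\Crn(K)-2k$, which together with \eqref{eq:chain} proves \eqref{eq:main1}.
\end{proof}

\begin{rem}
The conjecture is not rescued by defining the asymptotic crossing number through a single satellite and counting all its crossings. For the cables in \eqref{eq:main2},
\[
\limsup_{d\to\infty}\frac{\Crn(K')}{d^2}\leq\Crn(K)-\frac k2.
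\]
Satellites of winding number zero are affected too. Inserting a clasp in the diagram \eqref{eq:parallel} with $d=2$ gives a twisted Whitehead double of $K$ with at most $4\Crn(K)-2k+2$ crossings, which is less than $4\Crn(K)$ for $k\geq2$.
\end{rem}

\begin{rem}
The link of Theorem \ref{thm:link} is explicit, but the compactness argument in Theorem \ref{thm:twist} gives no value for the number of twists needed. Also, Theorem \ref{thm:main} shows that the difference $\Crn(K)-\Ac(K)$ is unbounded, but not that the ratio is. We do not know whether $\Ac(K)\geq c\,\Crn(K)$ holds for some universal constant $c>0$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AK} V.~I. Arnold and B.~A. Khesin, {\em Topological methods in hydrodynamics}, Springer, 1998.

\bibitem{BDL} S.~Baader, P.~Dehornoy and L.~Liechti, Signature and concordance of positive knots, {\em Bull. Lond. Math. Soc.} 50 (2018).

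\bibitem{BM} K.~L. Baker and K.~Motegi, The stable crossing number of a twist family of knots and the satellite crossing number conjecture, arXiv:2404.05308.

\bibitem{BP} R.~Benedetti and C.~Petronio, {\em Lectures on hyperbolic geometry}, Springer, 1992.

\bibitem{CKS} J.~Cantarella, R.~B. Kusner and J.~M. Sullivan, On the minimum ropelength of knots and links, {\em Invent. Math.} 150 (2002), 257--286.

\bibitem{dMSS} A.~de Mesmay, M.~Schaefer and E.~Sedgwick, Link crossing number is NP-hard, {\em J. Knot Theory Ramifications} 29 (2020).

\bibitem{FH} M.~H. Freedman and Z.-X. He, Divergence-free fields: energy and asymptotic crossing number, {\em Ann. of Math.} 134 (1991), 189--229.

\bibitem{FKP} D.~Futer, E.~Kalfagianni and J.~S. Purcell, On diagrammatic bounds of knot volumes and spectral invariants, arXiv:0901.0119.

\bibitem{GLM} C.~McA. Gordon, R.~A. Litherland and K.~Murasugi, Signatures of covering links, {\em Canad. J. Math.} 33 (1981), 381--394.

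\bibitem{Hatcher} A.~Hatcher, {\em Notes on basic 3-manifold topology}, Cornell University.

\bibitem{He} Z.-X. He, On the crossing number of high degree satellites of hyperbolic knots, {\em Math. Res. Lett.} 5 (1998), 235--245.

\bibitem{KMc} E.~Kalfagianni and R.~McConkey, Crossing numbers of cable knots, arXiv:2309.03814.

\bibitem{Ketchell} S.~Ketchell, The crossing number and arc index of satellite knots, arXiv:2609.20900.

\bibitem{Kirby} R.~Kirby (ed.), Problems in low-dimensional topology, in {\em Geometric topology (Athens, GA, 1993)}, Amer. Math. Soc., 1997.

\bibitem{KM} R.~Komendarczyk and A.~Michaelides, Ropelength, crossing number and finite type invariants of links, arXiv:1604.03870.

\bibitem{Lackenby} M.~Lackenby, The crossing number of satellite knots, arXiv:1106.3095.

\bibitem{Thurston} W.~P. Thurston, {\em The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

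\bibitem{Thurston82} W.~P. Thurston, Three-dimensional manifolds, Kleinian groups and hyperbolic geometry, {\em Bull. Amer. Math. Soc.} 6 (1982), 357--381.

\bibitem{Waldhausen} F.~Waldhausen, On irreducible 3-manifolds which are sufficiently large, {\em Ann. of Math.} 87 (1968), 56--88.

\end{thebibliography}

\end{document}
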